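\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zmax}{\Z_{\max}}
\newcommand{\Rmax}{\R_{\max}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tr}[2]{\xrightarrow{#1\mid #2}}
\newcommand{\BD}{{\upshape({\bf B})}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newenvironment{pf}{\par\noindent{\bf Proof.}}{\hspace*{\fill}$\square$\par\medskip}

\begin{document}
\title{Unambiguity and Sequentiality of Max-Plus Automata are EXPSPACE-Complete}
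\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study max-plus automata with rational weights and unrestricted ambiguity.
Deciding whether the series of such an automaton is unambiguous is
EXPSPACE-complete, and so is deciding whether it is sequential. When an
equivalent unambiguous or sequential automaton exists, there is one of doubly
exponential size, and a family of examples shows that doubly exponential size
can be necessary. For arbitrary real weights, no algorithm working by additions
and comparisons decides either property.
\end{abstract}

\section{Introduction}

A \emph{max-plus automaton} assigns to a word the largest weight of a successful
path reading it, the weight of a path being the sum of the weights of its arcs.
The resulting series is \emph{unambiguous} if it can be obtained from an
automaton with at most one successful path per word, and \emph{sequential} if it
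can be obtained from a deterministic automaton. Neither is always possible. This
paper determines how hard it is to find out.

For a long time, progress on this question followed the degree of ambiguity of
the input. Mohri~\cite{Mohri}, adapting work of Choffrut~\cite{Choffrut}, decided
sequentiality for unambiguous automata. Klimann, Lombardy, Mairesse and
Prieur~\cite{KLMP} decided both properties for finitely ambiguous automata, and
Kirsten and Lombardy~\cite{KL} did so for polynomially ambiguous ones. The
restriction on ambiguity was recently removed, for integer weights, by Almagor,
Arbel and Sheinvald. They proved that sequentiality is decidable and
PSPACE-hard~\cite{AAS1}, reduced unambiguity to sequentiality~\cite{AAS2}, and
then obtained a primitive recursive upper bound~\cite{AAS3}. As far as we know,
these were the best bounds for general automata. Over a one-letter alphabet,
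sequentiality is coNP-complete~\cite{unary}.

We improve both the lower and the upper bound, and they meet: \emph{unambiguity
and sequentiality are EXPSPACE-complete} (Theorem~\ref{th-main}, at the end of
the paper). Moreover, if an automaton with $n$ states and integer weights in
$[-W,W]$, $W\geq 2$, has an unambiguous or a sequential equivalent, then it has
one with $W^{n^{O(n)}}$ states, whereas $2^{2^{\Omega(n)}}$ states may be needed.
The proof does not rely on the earlier decidability results for ambiguous
automata, so it also gives a short new proof of decidability. By a change of
signs, everything applies to min-plus automata.

The theorem of~\cite{KLMP} is stated for real weights, in a model where additions
and comparisons of reals are elementary steps. In that model it cannot be
extended to all automata (\S\ref{ss-real}), so some assumption on the weights is
necessary.

Section~\ref{se-ex} contains the examples and the lower bounds.
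Section~\ref{se-def} expresses unambiguity as the boundedness of a certain
defect. Section~\ref{se-main} shows that this defect, if bounded, is at most
doubly exponential.

\section{Preliminaries}

\subsection{Max-plus automata and series}

Products of matrices are taken in the semiring
$\Rmax=(\R\cup\{-\infty\},\max,+)$, so that $(AB)_{pq}=\max_r(A_{pr}+B_{rq})$.
For scalars we keep the usual notation. The largest entry of a matrix or vector
$A$ is denoted by $\nm{A}$. If it is finite, the \emph{normalized} matrix
$\widehat A$ is obtained by subtracting $\nm A$ from every entry.

A max-plus automaton over the alphabet $\Sigma$, with set of states $Q$, is given
by a row vector $\alpha$, a morphism $\mu:\Sigma^*\to\Rmax^{Q\times Q}$ and a
column vector $\beta$. It recognizes the series $S(w)=\alpha\mu(w)\beta$, whose
\emph{support} is $\{w\mid S(w)\neq-\infty\}$. Its \emph{weights} are the finite
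entries of $\alpha$, of $\beta$ and of the $\mu(a)$, $a\in\Sigma$. We write
$p\tr{a}{x}q$ when $\mu(a)_{pq}=x$ is finite. Multiplying all weights by a common
denominator does not affect our questions. Hence, except in \S\ref{ss-real}, the
automata given as input have integer weights, written in binary.

\subsection{Ambiguity and Sequentiality}

An automaton is \emph{trim} if all its states lie on successful paths. It is
\emph{unambiguous} if no word labels two successful paths. It is
\emph{sequential} if it has one initial state and each row of each $\mu(a)$ has
at most one finite entry. It has the \emph{twin property} if, whenever two states
can be reached from initial states by a common word, any two circuits around them
with a common label have the same weight. A series is \emph{Lipschitz} if there
is a constant $c$ such that $|S(uv)-S(uv')|\leq c(|v|+|v'|)$ whenever $uv$ and
$uv'$ are in the support. We use the following result
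of~\cite{Choffrut,Mohri}, in the form recalled in~\cite[\S2.4]{KLMP}.

\begin{thm}\label{th-twin}
For a trim unambiguous automaton over $\Rmax$, the following are equivalent: it
has the twin property; its series is sequential; its series is Lipschitz.
\end{thm}

The \emph{weighted subset construction}~\cite{Mohri} has the normalizations of
the vectors $\alpha\mu(w)$ as states. On the letter $a$, it goes from $z$ to the
normalization of $z\mu(a)$, with weight $\nm{z\mu(a)}$. The initial weight is
$\nm\alpha$, and the final weight of $z$ is $z\beta$. When it is finite, this is
a sequential automaton recognizing $S$.

Call a series $S:\Sigma^*\to\Z$ \emph{quasi-additive} if $|S(uv)-S(u)-S(v)|$ is
bounded. The next lemma is an instance of the known characterization of
sequentiality by gaps~\cite{FJLPR,AAS1}.

\begin{lem}\label{le-qa}
A quasi-additive series recognized by a max-plus automaton is sequential.
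\end{lem}

\begin{pf}
Take a trim automaton, and let $C$ bound $|S(uv)-S(u)-S(v)|$. Fix for each state
a path to a final state and a path from an initial state. Completing with these
paths and using quasi-additivity, we find $c$ such that
$\nm{\alpha\mu(u)}\leq S(u)+c$ and $\nm{\mu(v)\beta}\leq S(v)+c$ for all $u,v$.
After reading $u$, a successful path of maximal weight for $uv$ has therefore
collected at least
\[
S(uv)-S(v)-c\;\geq\;\nm{\alpha\mu(u)}-C-2c .
\]
Modify the weighted subset construction by turning into $-\infty$, at each step,
the coordinates smaller than $-C-2c$. It becomes finite, and no successful path
of maximal weight is lost.
\end{pf}

\section{A Hierarchy of Sequential Series}\label{se-ex}

We build sequential series, level after level, each of which can count up to the
square of what the previous one can. Repeated squaring is the idea of Lipton's
lower bound for Petri nets~\cite{Lipton}. The additional difficulty here is that
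each level has to remain sequential on all words, including those that do not
count properly.

\subsection{Checkers}

\begin{defn}
A \emph{checker} is a quasi-additive series $S:\Gamma^*\to\N$ recognized by a
max-plus automaton. A word $u$ is \emph{correct} if $S(u)=0$. For
$T\subseteq\Gamma$, let $|u|_T$ be the number of letters of $u$ that lie in $T$.
The checker has \emph{range} $K\in\N$ on $T$ if $K$ is the maximum of $|u|_T$
over the correct words.
\end{defn}

Let $S$ be such a checker. Let $\B=(\alpha,\mu,\beta)$ be an automaton over an
alphabet $\Sigma$ disjoint from $\Gamma$, with weights in $\{-1,0,1\}$. Assume
that it has a \emph{neutral} state $o$, meaning that
$\alpha_o=\beta_o=\mu(a)_{oo}=0$ for all $a\in\Sigma$. For $u\in\Gamma^*$, define
a matrix indexed by the states of $\B$:
\[
N(u)_{oo}=S(u),\qquad N(u)_{pp}=0\ \ (p\neq o),\qquad
N(u)_{pq}=-|u|_T\ \ (p\neq q).
\]
Define a series $S'$ over $\Gamma\cup\Sigma$ as follows, where $u_j\in\Gamma^*$
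and $a_j\in\Sigma$:
\[
S'(u_0a_1u_1\cdots a_mu_m)=\alpha N(u_0)\mu(a_1)N(u_1)\cdots\mu(a_m)N(u_m)\beta .
\]
Finally, let $J_K$ be the matrix with $0$ on the diagonal and $-K$ elsewhere, and
set
\[
\B_K(a_1\cdots a_m)=\alpha J_K\mu(a_1)J_K\cdots\mu(a_m)J_K\beta .
\]
Thus $\B_K$ is what $\B$ computes when a path may \emph{jump} to any other state
at the price $K$. The neutral state ensures that $\B_K\geq0$.

\begin{lem}\label{le-level}
The series $S'$ is a checker. The projections on $\Sigma^*$ of its correct words
are exactly the words $v$ such that $\B_K(v)=0$.

If $S$ is recognized with $d$ states, weights in $\{-1,0,1\}$, and initial and
final weights $0$, and if $\B$ has $d'$ states, then $S'$ is recognized with
$d+d'$ states and weights in $\{-1,0,1\}$. The initial (resp.\ final) weights are
among those of $\B$.
\end{lem}

\begin{pf}
Let $\nu$ be the morphism on $\Gamma^*$ of the disjoint union of the following:
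the automaton of $S$; a copy of each $p\neq o$, with loops of weight $0$; and a
state $s$ with loops of weight $-1$ on $T$ and $0$ on $\Gamma\setminus T$. Let
the matrix $\lambda$ link $o$ to the automaton of $S$ through its initial vector
and, with weight $0$, each $p\neq o$ to its copy and every state of $\B$ to $s$.
Define $\rho$ symmetrically, with the final vector. Then
$N(u)=\lambda\nu(u)\rho$. Setting $\nu(a)=\rho\mu(a)\lambda$ for $a\in\Sigma$, we
obtain an automaton $(\alpha\lambda,\nu,\rho\beta)$ for $S'$ with the announced
size and weights.

The path that stays in $o$ gives $S'(u_0a_1\cdots u_m)\geq\sum_jS(u_j)\geq0$. In
a word that is correct for $S'$, all the $u_j$ are therefore correct. Hence
$N(u_j)\geq J_K$ entrywise, and $\B_K(a_1\cdots a_m)=0$. For the converse, take
for every $u_j$ a correct word with $|u_j|_T=K$, so that $N(u_j)=J_K$.

It remains to prove quasi-additivity. We claim that every vector
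$z=\alpha N(u_0)\mu(a_1)\cdots N(u_{j-1})\mu(a_j)$, $j\geq0$, satisfies
\begin{equation}\label{eq-neutral}
z_o\geq\nm z-K-1 .
\end{equation}
This holds for $\alpha$. Suppose that it holds for $z$, and let
$z'=zN(u)\mu(a)$. If $u$ is correct, all entries of $N(u)$ lie in $[-K,0]$, so
$z'_o\geq\nm z-K$ and $\nm{z'}\leq\nm z+1$. Otherwise
\[
z'_o\geq z_o+S(u)\geq z_o+1,\qquad \nm{z'}\leq\max(z_o+S(u),\nm z)+1 .
\]
In both cases $z'$ satisfies~\eqref{eq-neutral}. By symmetry, so does every
column vector $y=\mu(a_{j+1})N(u_{j+1})\cdots\mu(a_m)N(u_m)\beta$. Since
$\nm{N(u)}=N(u)_{oo}$, we get
\[
0\leq zN(u)y-\bigl(z_o+S(u)+y_o\bigr)\leq2K+2
\]
for all such $z,y$ and all $u\in\Gamma^*$. Now cut a word in two. This cuts some
$u_j$ as $u'u''$. The values of $S'$ on the word and on its two parts are
$zN(u'u'')y$, $zN(u')\beta$ and $\alpha N(u'')y$. Up to $2K+2$, they are
$z_o+S(u'u'')+y_o$, $z_o+S(u')$ and $S(u'')+y_o$. As $S$ is quasi-additive, so is
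$S'$.
\end{pf}

\subsection{Series that need doubly exponentially many states}

\begin{prop}\label{pr-big}
For every $k\geq0$ there is a checker $S_k$ of range $2^{2^k}-1$ on some set of
letters, recognized with $3k+2$ states, weights in $\{-1,0,1\}$, and initial and
final weights $0$. The series $S_k$ is sequential, and every unambiguous
automaton recognizing it has at least $2^{2^k}$ states.
\end{prop}

\begin{pf}
Let $S_0(c^m)=\max(0,m-1)$. It has range $1$ on $\{c\}$, and it is recognized by
$p\tr{c}{0}q\tr{c}{1}q$, with $p$ initial and both states final.

Suppose that $S_k$ has range $K$. Take two new letters $a,b$. Let $\B$ have a
neutral state $o$, two further states $x,y$ that are not initial and have final
weight $0$, and the further transitions
\[
x\tr{a}{1}x,\qquad x\tr{b}{0}o,\qquad y\tr{a}{0}y,\qquad y\tr{b}{1}y .
\]
A stay in $x$ or in $y$ can only begin with a jump. So $\B_K(v)=0$ if $v$ has no
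factor $a^{K+1}$ and at most $K$ letters $b$. Otherwise a single jump, to $x$ or
to $y$, yields a positive weight. The longest word with $\B_K(v)=0$ is thus
$(a^Kb)^Ka^K$, of length $(K+1)^2-1$. We set $S_{k+1}=S_k'$ and apply
Lemma~\ref{le-level}.

Sequentiality follows from Lemma~\ref{le-qa}. Let $K=2^{2^k}-1$ be the range of
$S_k$ on $T$, and let $u$ be correct with $|u|_T=K$. In an unambiguous automaton
for $S_k$ with at most $K$ states, the successful path of $u$ contains a circuit
that reads a letter of $T$. Deleting this circuit and doubling it both give
nonnegative values, so its weight is $0$. Doubling it then gives a correct word
with more than $K$ letters of $T$, which is impossible.
\end{pf}

\subsection{Series that simulate a counter machine}

A counter machine has a finite control and counters in $\N$, initially $0$. Each
transition increments a counter, decrements a positive counter, or checks that a
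counter is $0$. Storing the two halves of a Turing tape as integers~\cite{FMR}
shows that the following problem is EXPSPACE-hard: given $k$ in unary and a
deterministic counter machine whose counters never exceed $X=2^{2^k}$, does the
machine reach its halting state?

\begin{prop}\label{pr-hard}
From such a machine one can build, in polynomial time, an automaton over two
letters with weights in $\{-1,0,1\}$, whose series is sequential if the machine
does not halt, and is not unambiguous if it halts.
\end{prop}

\begin{pf}
We follow each counter with two opposite paths, as in~\cite{ABK}. The letters of
$\B$ are the transitions of the machine. Besides a neutral state $o$, it contains
the following.
\begin{itemize}
\item[--] A complete deterministic automaton that accepts the paths of the
control graph from the initial state to the halting state. All its states are
made final, and all its weights are $0$, except that the rejecting states have
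final weight $1$.
\item[--] For each counter $i$, two non-final states $i^+$ and $i^-$ of initial
weight $0$. A letter that changes the counter by $\epsilon\in\{-1,0,1\}$ loops on
$i^\pm$ with weight $\pm\epsilon$. In addition, a zero test of $i$ leads from
$i^+$ to $o$ with weight $0$, and a decrement of $i$ leads from $i^-$ to $o$ with
weight $1$.
\end{itemize}
Let $K=X^4-1\geq2X+1$ be the range of $S_{k+2}$. If $v$ is not a halting
computation, then $\B_K(v)\geq1$: either the deterministic automaton rejects $v$,
or the first illegal test or decrement provides a path of positive weight. Let
now $v$ be a halting computation. A successful path without jumps has weight at
most $0$. Any sequence of consecutive transitions along $v$ has weight at most
$X$, so a path with $j\geq1$ jumps has weight at most $(j+1)X+1-jK\leq0$. Hence
$\B_K(v)=0$.

Applied to $S_{k+2}$ and $\B$, Lemma~\ref{le-level} gives a checker $H$ that has
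a correct word if and only if the machine halts. With a new letter $\#$, set
\[
R(w_1\#w_2\#\cdots\#w_m)=\max\Bigl(m,\ \sum_{j=1}^mH(w_j)\Bigr).
\]
To recognize $R$, add $\#$-transitions from the final to the initial states of
the automaton of $H$, carrying the final weights, and add one state that computes
$m$. The weights stay in $\{-1,0,1\}$.

If no word is correct, then $R=\sum_jH(w_j)$. This series is quasi-additive,
hence sequential. Suppose instead that $H(u)=0$. Take $v=c^3$ and
$h=H(v)\geq S_0(v)=2$. Then
\[
R\bigl((u\#)^p(v\#)^qu\bigr)=\max(p+q+1,\ hq).
\]
Assume that an unambiguous automaton with $d$ states recognizes $R$. For $p=q=d$,
the successful path has circuits labelled $(u\#)^s$ and $(v\#)^t$ with
$s,t\geq1$. So the value at $(p,q)=(d+is,d+jt)$ is an affine function of
$(i,j)\in\N^2$. But increasing $i$ by one adds $s$ when $j=0$ and $i$ is large,
and adds $0$ when $i=0$ and $j$ is large. Hence $R$ is not unambiguous.

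Finally, encode the letters by binary words of a common length, and subdivide the
transitions accordingly. If $R$ is sequential, so is the encoded series. If the
encoded series is unambiguous, so is $R$.
\end{pf}

Adding $1$ to all the weights, or subtracting $1$, preserves both properties. So
the lower bound also holds for nonnegative weights, and for nonpositive ones.

\subsection{A series with an irrational weight}\label{ss-real}

Finiteness properties of max-plus matrices are known to depend on the rationality
of their entries, see~\cite{Gaubert}. Here is a consequence for our problems. For
$0<\theta<1$, let $S^\theta$ be the series given by
\[
\alpha=\begin{pmatrix}0&0\end{pmatrix},\quad
\mu(a)=\begin{pmatrix}\theta&-1\\-1&0\end{pmatrix},\quad
\mu(b)=\begin{pmatrix}0&-1\\-1&1\end{pmatrix},\quad
\beta=\begin{pmatrix}0\\0\end{pmatrix}.
\]

\begin{prop}\label{pr-real}
The series $S^\theta$ is sequential if $\theta$ is rational, and is not
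unambiguous otherwise. Hence no algorithm that handles real numbers by additions,
subtractions and comparisons decides either property, even for two-state
automata.
\end{prop}

\begin{pf}
Let $\delta(w)\in[-2,2]$ be the first coordinate of $\alpha\mu(w)$ minus the
second. If $\theta$ is rational, $\delta$ takes finitely many values, so the
weighted subset construction is finite.

Let $\theta$ be irrational. If $|\delta(w)|\leq1$, then
$\delta(wa)=\delta(w)+\theta$ and $\delta(wb)=\delta(w)-1$. Starting from the
empty word, append $a$ when $\delta\leq0$ and $b$ when $\delta>0$. The successive
values of $\delta$ are distinct, they lie in $(-1,\theta]$, and infinitely many
are positive. For the positive ones,
$S^\theta(wb)-S^\theta(w)=1-\delta(w)$. In a sequential automaton this difference
would depend only on the state reached by $w$, so $S^\theta$ is not sequential.
It is Lipschitz, since appending a letter changes it by at most $1$. By
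Theorem~\ref{th-twin}, it is not unambiguous.

Run an algorithm on some $\theta$ outside the $\Q$-span $V$ of $1$ and of the
constants of its program. If it stops, it has tested the signs of finitely many
numbers $m\theta+c$ with $m\in\Z$ and $c\in V$. Those with $m\neq0$ are nonzero.
So it gives the same answer for every rational number close enough to $\theta$.
\end{pf}

\section{From Unambiguity to Bounded Defect}\label{se-def}

The ideas in this section are known. Matrices restricted to the useful states are
the metatransitions of~\cite{KL}, and Proposition~\ref{pr-def} is a variant of
the characterization of unambiguity by gaps in~\cite{AAS2}. We prove it because
we need the size of the construction.

A \emph{graph of matrices} is a finite directed graph, possibly with multiple
edges, in which each vertex $v$ carries a nonempty set $Q_v$ of at most $n$
states, and each edge from $v$ to $v'$ carries a matrix in
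$\Zmax^{Q_v\times Q_{v'}}$. A sequence $e$ of consecutive edges is called a
\emph{walk}. Its matrix $M(e)$ is the product of the matrices of its edges, and
is the identity for an empty walk. We set $\nm e=\nm{M(e)}$. Two walks are
\emph{parallel} if they have the same origin and the same end.

The word \emph{path} is reserved for sequences of states. A path over $e$ goes
through a finite entry of the matrix of each edge of $e$. For a factor $f$ of $e$
(always understood with its position), $\pi(f)$ is the sum of the entries used by
the path $\pi$ along $f$. A path from $p$ to $q$ over $e$ is \emph{optimal} if
$\pi(e)=M(e)_{pq}$.

From now on, $\A=(\alpha,\mu,\beta)$ is an automaton with at most $n$ states and
integer weights in $[-W,W]$, where $n,W\geq2$. Its series $S$ is assumed to have
nonempty support. Let $I$ and $F$ be its sets of initial and final states. For a
set $P$ of states, $Px$ and $xP$ are the sets of successors and of predecessors
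of $P$ under the word $x$. We define a graph of matrices $\G$.
\begin{itemize}
\item[--] The \emph{inner} vertices are the pairs $(P,R)=(Ix,yF)$ with $xy$ in
the support. The set of states of $(P,R)$ is $P\cap R$.
\item[--] There is an edge labelled $a$ from $(P,R)$ to $(P',R')$ when $P'=Pa$
and $R=aR'$. Its matrix is the restriction of $\mu(a)$.
\item[--] There are a \emph{source} and a \emph{sink}, with one state each. The
source has an edge to each $(I,R)$, and each $(P,F)$ has an edge to the sink.
These edges are labelled by the empty word and carry the restrictions of $\alpha$
and $\beta$.
\end{itemize}
The graph $\G$ has at most $4^n+2$ vertices, and each of them lies on a walk from
the source to the sink. A word labels such a walk if and only if it is in the
support. This walk is then unique, since the sets $P$ are determined from the
left and the sets $R$ from the right, and the paths over it are the successful
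paths of the word. Every row and every column of the matrix of an edge has a
finite entry. Hence $\nm e$ is always finite, and adding an edge at either end of
$e$ changes it by at most $W$.

The \emph{defect} of two consecutive walks $e,e'$ is
$\nm e+\nm{e'}-\nm{ee'}\geq0$. We consider the following property \BD:
\begin{center}
\emph{The defects of consecutive walks of $\G$ are bounded.}
\end{center}

For an integer $C\geq0$, define a deterministic device $\U_C$ that reads the
walks starting at the source. At a vertex $v$ it stores two row vectors $z^-,z^+$
indexed by $Q_v$. Both are $(0)$ at the source. On an edge with matrix $M$, it
\emph{fails} if $\nm{z^-M}\neq\nm{z^+M}$. Otherwise it outputs this common value
and normalizes $z^-M$ and $z^+M$. It then replaces the coordinates smaller than
$-C$ by $-\infty$ in the first vector, and by $-C$ in the second. It has at most
$4^n(C+2)^{2n}$ configurations $(v,z^-,z^+)$ with $v$ inner, and its outputs lie
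in $[-W,W]$.

\begin{prop}\label{pr-def}
$i)$ If $S$ is unambiguous, then \BD{} holds.

\noindent $ii)$ If all defects are at most $C$, then $\U_C$ never fails.

\noindent $iii)$ If $\U_C$ never fails, its reachable inner configurations form a
trim unambiguous automaton recognizing $S$, in which every word leads to at most
$2^n$ states.
\end{prop}

\begin{pf}
$i)$ Let $\U$ be an unambiguous automaton for $S$. It is enough to consider walks
$e,e'$ that meet at an inner vertex $v$. At the price of a bounded change in the
defect, we may assume that $e$ starts at the source and that $e'$ ends at the
sink. Let $x$ and $y$ be their labels. Let $x_0$ be a shortest word that leads
from the initial states to the same sets of states as $x$, both in $\A$ and in
$\U$. Choose $y_0$ symmetrically for $y$. These words have bounded length, and
they label walks from the source to $v$ and from $v$ to the sink. So, with
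constants independent of $e$ and $e'$,
\[
S(xy_0)=\nm e+O(1),\qquad S(x_0y)=\nm{e'}+O(1),\qquad S(x_0y_0)=O(1).
\]
Exactly one state of $\U$ is reached by $x$ and accepts $y$. The successful paths
of $xy$, $xy_0$, $x_0y$ and $x_0y_0$ all go through it at the junction. Thus
$S(xy)+S(x_0y_0)=S(xy_0)+S(x_0y)$. Since $S(xy)=\nm{ee'}$, the defect is bounded.

$iii)$ Suppose that $\U_C$ has read $e$ without failing, with total output $m$.
By induction, $m+z^-\leq M(e)\leq m+z^+$ coordinatewise, so $m=\nm e$. Use the
outputs on the edges leaving the source as initial weights, and those on the
edges entering the sink as final weights. The successful paths of the resulting
automaton correspond bijectively to the walks from the source to the sink. It is
therefore trim and unambiguous, and it recognizes $S$. The state reached by a
word $x$ is determined by the set $R$ in its vertex $(Ix,R)$.

$ii)$ Suppose that there is no failure before the last edge of $e$. Then the
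total output on each proper prefix $e_1$ of $e=e_1e_2$ is $\nm{e_1}$. A path of
weight $\nm e$ has weight at least $\nm e-\nm{e_2}\geq\nm{e_1}-C$ on $e_1$, so it
is never erased from $z^-$. A coordinate of $z^+$ raised to $-C$ after $e_1$
contributes at most $\nm{e_1}-C+\nm{e_2}\leq\nm e$ at the end. Both computations
therefore reach the total $\nm e$, and there is no failure on the last edge.
\end{pf}

\section{The Complexity Result}\label{se-main}

We prove that, under \BD, all defects are at most $W^{n^{O(n)}}$. It is
convenient to bound another quantity.

\begin{defn}
Let $\pi$ be a path over a walk $e$ of $\G$. Its \emph{loss} on a factor $f$ is
$\nm f-\pi(f)$. Its \emph{lag} is its largest loss on a factor of $e$. The
\emph{lag of $e$} is the least lag of a path over $e$.
\end{defn}

An edge has lag $0$, and the lag of a walk bounds the lags of its factors. Losses
and lags of paths are subadditive under concatenation. If $ee'$ has lag at most
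$x$, the defect of $e,e'$ is at most $2x$. We shall also use the following fact:
\begin{equation}\label{eq-lag}
\text{if $e$ has lag $\leq x$, a path of loss $\ell$ on $e$ has lag $\leq\ell+3x$.}
\end{equation}
Indeed, let $\sigma$ have lag at most $x$, let $\pi$ have loss $\ell$, and write
$e=f'ff''$. Then
\[
\pi(f)\geq\nm e-\ell-\nm{f'}-\nm{f''}\geq\sigma(f)-\ell-2x\geq\nm f-\ell-3x .
\]

The bound on lags is proved by induction on the number of paths that cross a walk
while staying independent of one another. We call them lanes. They play the part
of the coordinates of the product automaton in~\cite{KLMP}, and a lane of small
lag corresponds to a victorious coordinate.

\subsection{Lanes and pumping}

The following notion, a weighted form of fooling sets, applies to any graph of
matrices.

\begin{defn}
Let $K\geq0$. Two finite entries $(p,q)$ and $(p',q')$ of $M=M(e)$ are
\emph{$K$-exchangeable} if
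\[
M_{pq'}+M_{p'q}\geq M_{pq}+M_{p'q'}-K .
\]
The \emph{rank} $\rk_K(e)$ is the largest size of a set of finite entries no two
of which are $K$-exchangeable. Optimal paths $\lambda_1,\dots,\lambda_r$
realizing $r$ such entries are called \emph{$K$-lanes} of $e$.
\end{defn}

Entries in the same row are exchangeable, so $\rk_K(e)\leq n$. The rank does not
increase with $K$.

\begin{lem}\label{le-lanes}
Let $\lambda_1,\dots,\lambda_r$ be $K'$-lanes of $e$, and let $f$ be a factor of
$e$. Their restrictions are $K'$-lanes of $f$. If $K\leq K'$ and
$\rk_K(f)\leq r$, then every finite entry of $M(f)$ is $K$-exchangeable with the
entry of some $\lambda_i$.
\end{lem}

\begin{pf}
A restriction of an optimal path is optimal. If two restrictions were
$K'$-exchangeable, crossing the two lanes inside $f$ would show that their
entries in $M(e)$ are $K'$-exchangeable. Finally, an entry that is
$K$-exchangeable with no lane would give $\rk_K(f)\geq r+1$.
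\end{pf}

\begin{lem}\label{le-pump}
Let $X_1,\dots,X_L$ be matrices with at most $n$ rows and columns, whose product
is defined, and in which some finite entries are \emph{marked}. Give the
positions $0,\dots,L$ labels from a set of size $N$, in such a way that the label
of a position determines the set of states at that position. If $L\geq N4^{n^2}$,
there are positions $s<t$ with the same label and with the following property.
For every $k\geq1$, if a path through
\[
X_1\cdots X_s\,(X_{s+1}\cdots X_t)^k\,X_{t+1}\cdots X_L
\]
uses a marked entry, then so does some path with the same ends through
$X_1\cdots X_L$.
\end{lem}

\begin{pf}
Let $A_l$ be the set of pairs of states joined by a path through $X_1\cdots X_l$,
and let $A'_l$ be the set of pairs joined by such a path that uses a marked
entry. The pair $(A_l,A'_l)$ is a function of $(A_{l-1},A'_{l-1})$ and of $X_l$
with its marks. Choose $s<t$ with the same label and the same pair. Repeating
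$X_{s+1}\cdots X_t$ does not change the pair obtained at the end.
\end{pf}

\subsection{Limits of walks}

The set $\{0,-1,-2,\dots\}\cup\{-\infty\}$ is compact for the usual topology.
Products of matrices over it are continuous, and so is $\nm{\cdot}$. Our aim is
to show that the very low entries of a walk of small lag can be sent to $-\infty$
by pumping, while its high entries stay exactly as they are.

We begin with nonpositive weights. The next lemma is a form of the limitedness
theorem of Hashiguchi~\cite{Hashiguchi}, in the topological setting of
Leung~\cite{Leung}; see also Simon~\cite{Simon}. What matters for us is that the
number of vertices does not occur in the exponent.

\begin{lem}\label{le-dist}
Let $\cH$ be a graph of matrices with at most $N$ vertices, whose edges have
their finite entries in $[-C,0]$. Set $\kappa=4(n+1)N8^{n^2}$. For every walk
$e$, the closure of $\{M(e')\mid e'\text{ parallel to }e\}$ contains a matrix $X$
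such that
\[
X_{pq}\neq-\infty\ \Longrightarrow\ M(e)_{pq}\geq-C\kappa^{n+1}.
\]
\end{lem}

\begin{pf}
Call $e$ \emph{$b$-tame} if this closure contains a \emph{witness} $X$ that has
its entries equal to $0$ in the same places as $M(e)$, and such that
$X_{pq}\neq-\infty$ implies $M(e)_{pq}\geq-b$. Empty walks are $0$-tame, and
edges are $C$-tame. The places of the entries $0$ in a product depend only on
their places in the factors. So the concatenation of a $b$-tame walk and a
$b'$-tame walk is $(b+b')$-tame.

Let $\cH^0$ be obtained from $\cH$ by turning all negative entries into
$-\infty$, and let $\rho(e)$ be the rank $\rk_0(e)$ computed in $\cH^0$. We show,
for $r=n+1,n,\dots,0$, that every walk with $\rho(e)\geq r$ is
$C\kappa^{n+1-r}$-tame. For $r=n+1$ there is no such walk. Let $r\leq n$, set
$b=C\kappa^{n-r}$, and let $e$ have $r$ lanes in $\cH^0$.

Cut $e$ from left to right as $e_1\cdots e_me'$. Each \emph{piece} $e_t$ is the
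shortest nonempty prefix of what remains such that $\rho(e_t)\leq r$, and $e'$
has no such prefix. By induction, $e'$ is $b$-tame, and so is each piece deprived
of its last edge. Hence $e_t$ is $2b$-tame, with a witness $X_t$.

Form groups of $L=N8^{n^2}$ consecutive pieces, leaving fewer than $L$ pieces at
the end. Apply Lemma~\ref{le-pump} to the witnesses of one group. Mark the
entries $0$, and label a position by its vertex together with the places of the
entries $0$ in the product of the witnesses of the group up to that position. All
the pumped products have their entries $0$ in the same places as the original
product. Let $Y$ be an accumulation point of these products as $k\to\infty$. If
$Y_{pq}$ is finite, it is the weight of a path through arbitrarily many matrices,
and such a path must use an entry $0$. So some path from $p$ to $q$ through the
original witnesses of the group uses an entry $0$.

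Let $X$ be the product of the matrices $Y$ of the groups, of the witnesses of the
remaining pieces, and of the witness of $e'$. It lies in the required closure and
has the right entries $0$. If $X_{pq}$ is finite, we obtain a path $\pi$ from $p$
to $q$ over $e$ with weight at least $-2b$ on each piece, at least $-b$ on $e'$,
and $0$ on at least one piece of each group.

By Lemma~\ref{le-lanes} in $\cH^0$, to each piece on which $\pi$ has weight $0$
we can assign a lane with which $\pi$ is exchangeable there. Inside this piece,
one can pass from $\pi$ to the lane, or from the lane to $\pi$, with weight $0$.
Take the first such piece $e_s$, and the last piece $e_t$ that is assigned the
same lane. If $s<t$, reroute $\pi$ through that lane. In any case the weight on
$e_s\cdots e_t$ is now $0$. Repeat this after $e_t$. No lane is used twice, so at
most $n+1$ sequences of consecutive pieces are left untreated. None of them
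contains a whole group, so each has fewer than $2L$ pieces. The new path has
weight at least $-4(n+1)Lb=-\kappa b$.
\end{pf}

We return to $\G$. A \emph{limit parallel to $e$} is a matrix in the closure of
$\{\hM(e')\mid e'\text{ parallel to }e\}$. Every limit $X$ satisfies $\nm X=0$.
In the next proof, weights are measured against a reference path, as they are
against the baseline run in~\cite{AAS1}.

\begin{lem}\label{le-limit}
There is an absolute integer constant $\gamma\geq1$ such that the following holds
with $g(x)=x^{\gamma n^3}$. Let $x\geq W$ be an integer, and let $e$ be a walk of
$\G$ of lag at most $x$. Then there is a limit $X$ parallel to $e$ such that:

\noindent $i)$ $X_{pq}=\hM(e)_{pq}$ as soon as one of the two is at least $-3x$;

\noindent $ii)$ if $X_{pq}$ is finite, so is $M(e)_{pq}$, and the optimal paths
from $p$ to $q$ over $e$ have lag at most $g(x)$.
\end{lem}

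\begin{pf}
Let $a_1,\dots,a_m$ be the edges of $e$, let $v_0,\dots,v_m$ be its vertices, and
let $\sigma$ be a path of lag at most $x$. For $q\in Q_{v_t}$, set
\[
h_t(q)=\max_{0\leq s\leq t}\ \max_p\
\bigl(M(a_{s+1}\cdots a_t)_{pq}-\sigma(a_{s+1}\cdots a_t)\bigr).
\]
Then $0\leq h_t(q)\leq x$, the lower bound coming from $s=t$. Define
\[
(A_t)_{pq}=M(a_t)_{pq}-\sigma(a_t)+h_{t-1}(p)-h_t(q).
\]
The entries of $A_t$ are nonpositive by the definition of $h_t$, and the finite
ones are at least $-3x$. The \emph{truncation} of a matrix is obtained by turning
the entries smaller than $-4x$ into $-\infty$. Let $T_t$ be the truncation of
$A_1\cdots A_t$. Since all entries are nonpositive, $T_t$ is also the truncation
of $T_{t-1}A_t$.

Let $\cH$ have the triples $(v_t,h_t,T_t)$ as vertices, equal triples being
identified. For each $t\geq1$, it has an edge with matrix $A_t$ from
$(v_{t-1},h_{t-1},T_{t-1})$ to $(v_t,h_t,T_t)$. The number of vertices is at most
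\[
N=(4^n+2)(x+1)^n(4x+2)^{n^2}=x^{O(n^2)} .
\]
Let $f$ be the walk of $\cH$ that takes the edges $1,\dots,m$ in order. Any walk
$f'$ parallel to $f$ projects onto a walk $e'$ of $\G$ parallel to $e$, and the
truncation of $M(f')$ is $T_m$. Set
\[
E(f')_{pq}=M(f')_{pq}-h_0(p)+h_m(q).
\]
By telescoping, $E(f')$ and $M(e')$ differ by a constant independent of $p,q$. If
$E(f')_{pq}\geq-3x$, then $M(f')_{pq}\geq-4x$, and likewise for $f$. So $E(f')$
and $E(f)$ agree wherever one of them is at least $-3x$. The number
$\eta=\nm{E(f)}=\nm e-\sigma(e)$ lies in $[0,x]$. It follows that
$\nm{E(f')}=\eta$, that $\hM(e')=E(f')-\eta$, and that $\hM(e')$ and $\hM(e)$
agree wherever one of them is at least $-3x$.

Apply Lemma~\ref{le-dist} to $f$, with $C=3x$, and take walks $f'$ whose matrices
converge to the matrix it provides. The corresponding $\hM(e')$ converge to a
limit $X$ that satisfies $i)$. If $X_{pq}$ is finite, then
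$M(f)_{pq}\geq-3x\kappa^{n+1}$, so $\hM(e)_{pq}\geq-3x\kappa^{n+1}-2x$.
By~\eqref{eq-lag}, the optimal paths from $p$ to $q$ have lag at most
$3x\kappa^{n+1}+5x=x^{O(n^3)}$.
\end{pf}

\begin{defn}
A set $\cF$ of paths over $e$ is \emph{persistent} if there is a limit $X$
parallel to $e$ such that, whenever $X_{pq}$ is finite, $\cF$ contains a path
from $p$ to $q$.
\end{defn}

A persistent set is nonempty, and every larger set is persistent. Property \BD{}
enters the proof only through the next lemma, whose conclusions do not depend on
the size of the bound in \BD.

\begin{lem}\label{le-prod}
Assume \BD, and let $e=e_1\cdots e_m$ be a walk of $\G$.

\noindent $i)$ If $X_t$ is a limit parallel to $e_t$ for each $t$, then
$X_1\cdots X_m$ has a finite entry, and its normalization is a limit parallel to
$e$.

\noindent $ii)$ If $\cF_t$ is persistent over $e_t$ for each $t$, then the paths
over $e$ whose restriction to each $e_t$ lies in $\cF_t$ form a persistent set.

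\noindent $iii)$ Let $x\geq W$ be an integer. If each $e_t$ has lag at most $x$,
then the paths over $e$ of lag at most $m\,g(x)$ form a persistent set. In
particular, $e$ has lag at most $m\,g(x)$.
\end{lem}

\begin{pf}
Let $\Delta$ bound the defects, and let $\hM(e_{t,k})\to X_t$ with $e_{t,k}$
parallel to $e_t$. The largest entry of $\hM(e_{1,k})\cdots\hM(e_{m,k})$ stays in
$[-(m-1)\Delta,0]$, and the normalization of this product is
$\hM(e_{1,k}\cdots e_{m,k})$. Letting $k\to\infty$ gives $i)$. A finite entry of
$X_1\cdots X_m$ comes from consecutive finite entries of the $X_t$, which gives
$ii)$. Point $iii)$ follows from $ii)$ and Lemma~\ref{le-limit}.
\end{pf}

\subsection{Walks of constant rank}

Set $L=n(4^n+2)4^{n^2}$. For an integer $D\geq W$, define
\begin{gather*}
D_0=3g(D)+2D,\qquad D_1=4(L+1)D_0,\qquad D_2=4g(D_1),\\
D_3=(L+2)\,g(D_2),\qquad D^*=n^2D_3+3D .
\end{gather*}
Throughout this subsection we assume \BD. We fix $r\in\{1,\dots,n\}$ and a walk
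$e=e_1\cdots e_m$ of $\G$ such that
\begin{equation}\label{eq-hyp}
\text{each $e_t$ has lag $\leq D$},\qquad \rk_D(e_t)\leq r,\qquad
\rk_{D^*}(e)\geq r .
\end{equation}
The $e_t$ are called \emph{pieces}, and a product of consecutive pieces is an
\emph{interval}. Fix $D^*$-lanes $\lambda_1,\dots,\lambda_r$ of $e$. Using
Lemma~\ref{le-lanes}, give each finite entry of each $M(e_t)$ one \emph{colour}
$i$ such that it is $D$-exchangeable with the entry of $\lambda_i$. A path over
an interval thus has a colour on each piece, determined by its states at the two
ends of the piece.

\begin{lem}\label{le-colour}
Let $\pi$ be a path over an interval, with colour $i$ on $e_s$ and on $e_t$,
where $s<t$.

\noindent $i)$ We have
$\pi(e_s\cdots e_t)\leq\nm{e_s}+\lambda_i(e_{s+1}\cdots e_{t-1})+\nm{e_t}+2D$.

\noindent $ii)$ If $\pi$ has lag at most $n^2D_3$, it has colour $i$ on all the
pieces in between.
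\end{lem}

\begin{pf}
Let $\Pi(u)$ and $\Lambda_j(u)$ be the weights collected by $\pi$ and $\lambda_j$
up to the end of $e_u$, and let $p_u$ and $q_{j,u}$ be their states at that
point. If $\pi$ has colour $j$ on $e_u$, set
\begin{align*}
x_u&=\Pi(u-1)+M(e_u)_{p_{u-1},\,q_{j,u}}-\Lambda_j(u),\\
y_u&=\Lambda_j(u-1)+M(e_u)_{q_{j,u-1},\,p_u}-\Pi(u).
\end{align*}
These numbers account for a switch inside $e_u$, from $\pi$ to $\lambda_j$ and
from $\lambda_j$ to $\pi$ respectively. Exchangeability gives $x_u+y_u\geq-D$.

Let $\pi'$ follow $\pi$, switch to $\lambda_i$ in $e_s$, and switch back to $\pi$
in $e_t$. Then
\begin{equation}\label{eq-switch}
\pi'(e_s\cdots e_t)-\pi(e_s\cdots e_t)=x_s+y_t\geq-2D-(y_s+x_t).
\end{equation}
The path that follows $\lambda_i$, switches to $\pi$ in $e_s$, and switches back
in $e_t$ has weight $\lambda_i(e)+y_s+x_t$. Since $\lambda_i$ is optimal,
$y_s+x_t\leq0$. Together with~\eqref{eq-switch}, this proves $i)$.

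Suppose that $\pi$ has colour $j\neq i$ on $e_u$, with $s<u<t$. Going from
$\lambda_i$ to $\pi$ in $e_s$, and then to $\lambda_j$ in $e_u$, gives a path
over $e$ of weight $\lambda_j(e)+y_s+x_u$. Going from $\lambda_j$ to $\pi$ in
$e_u$, and then to $\lambda_i$ in $e_t$, gives a path of weight
$\lambda_i(e)+y_u+x_t$. The two lanes are not $D^*$-exchangeable, so
$y_s+x_u+y_u+x_t<-D^*$. Hence $y_s+x_t<D-D^*$. By~\eqref{eq-switch}, the loss of
$\pi$ on $e_s\cdots e_t$ exceeds $D^*-3D=n^2D_3$. This proves $ii)$.
\end{pf}

The \emph{interior} of an interval is what remains after removing its first and
last pieces. Cut $e$ from left to right into \emph{blocks}, each block being the
shortest interval, starting where the previous one ends, whose interior has lag
greater than $D_1$. This leaves a remainder, possibly empty, whose interior has
lag at most $D_1$. By minimality, a block consists of three pieces and one walk
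of lag at most $D_1$. So, by Lemma~\ref{le-prod}~$iii)$, the blocks and the
remainder have lag at most $D_2$.

The central step is that any given colour can be interrupted in any block.

\begin{lem}\label{le-kill}
For every block and every colour $i$, the paths over the block that have lag at
most $D_3$ and are not of constant colour $i$ form a persistent set.
\end{lem}

\begin{pf}
It is enough to find an interval inside the block over which the paths that have
lag at most $L\,g(D_2)$ and are not of constant colour $i$ form a persistent set.
Indeed, the parts of the block on its two sides have lag at most $D_2$, and we
then conclude by Lemma~\ref{le-prod}~$ii)$ and~$iii)$.

\smallskip
$\bullet$ Assume that $\lambda_i$ has loss greater than $D_0$ on a piece $e_t$ of
the interior. Over $e_{t-1}e_te_{t+1}$, consider the paths that have lag at most
$g(D)$ on each of the three pieces. They form a persistent set by
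Lemma~\ref{le-prod}. Their weight is at least
\[
\nm{e_{t-1}}+\nm{e_t}+\nm{e_{t+1}}-3g(D)\;>\;
\nm{e_{t-1}}+\lambda_i(e_t)+\nm{e_{t+1}}+2D .
\]
By Lemma~\ref{le-colour}~$i)$, none of them has constant colour $i$.

\smallskip
$\bullet$ Assume that $\lambda_i$ has loss at most $D_0$ on each piece of the
interior. Then every path $\pi$ of constant colour $i$ over an interval $f$ of
the interior satisfies
\begin{equation}\label{eq-mono}
\pi(f)\leq\lambda_i(f)+3D_0 .
\end{equation}
This is clear for a single piece, and otherwise it follows from
Lemma~\ref{le-colour}~$i)$.

By~\eqref{eq-lag}, $\lambda_i$ has lag at most $D_0+3D\leq2D_0$ on each piece of
the interior. On the whole interior its lag exceeds $D_1$, as does that of any
path. Take a factor on which its loss exceeds $D_1$, and remove the incomplete
pieces at the two ends. We get an interval $f$ on which its loss exceeds
$D_1-4D_0=4LD_0$.

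Let $\sigma$ be a path over $f$ of weight $\nm f$. By~\eqref{eq-lag}, its lag is
at most $3D_2$. The difference $\sigma-\lambda_i$ exceeds $4LD_0$ on $f$, and it
is at most $D_0$ on each piece. Cut $f$ from left to right, as soon as this
difference exceeds $3D_0$ since the previous cut. Each interval so obtained
accounts for at most $4D_0$. Hence $f$ begins with $L$ intervals $f_1,\dots,f_L$
such that
\begin{equation}\label{eq-beat}
\sigma(f_l)>\lambda_i(f_l)+3D_0\qquad(1\leq l\leq L).
\end{equation}

Let $X_l$ be the limit given by Lemma~\ref{le-limit} for $f_l$ and $x=D_2$. Set
$c_l=\sigma(f_l)-\nm{f_l}\geq-3D_2$. The restriction of $\sigma$ to $f_l$ is
optimal, so the entry of $X_l$ between its ends is $c_l$, by
Lemma~\ref{le-limit}~$i)$. Mark the entries of $X_l$ that are at least $c_l$.
Label each position by its vertex and by the state of $\sigma$, and apply
Lemma~\ref{le-pump}. Let $P_k$ be the pumped products. By
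Lemma~\ref{le-prod}~$i)$, each $\widehat{P_k}$ is a limit parallel to
$f_1\cdots f_L$. So is an accumulation point $Y$ of this sequence.

The path $\sigma$ can be pumped along with the matrices, since it has the same
state at the two ends of the repeated factor. A path through $P_k$ that uses no
marked entry gains, on every matrix, at least $1$ less than this pumped path. Its
weight is therefore at most $\nm{P_k}-k$.

Now let $Y_{pq}$ be finite. For some $k$ we have $(P_k)_{pq}>\nm{P_k}-k$, so a
path from $p$ to $q$ through $P_k$ uses a marked entry. By Lemma~\ref{le-pump},
so does a path from $p$ to $q$ through $X_1\cdots X_L$. Replace its $l$-th step
by an optimal path over $f_l$, for every $l$. By Lemma~\ref{le-limit}~$ii)$, this
gives a path $\pi$ over $f_1\cdots f_L$ of lag at most $L\,g(D_2)$. At the marked
step, Lemma~\ref{le-limit}~$i)$ gives $\pi(f_l)\geq\sigma(f_l)$.
By~\eqref{eq-mono} and~\eqref{eq-beat}, $\pi$ is not of constant colour $i$.
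\end{pf}

\begin{prop}\label{pr-const}
Under \BD{} and~\eqref{eq-hyp}, the walk $e$ has lag at most $D^*$.
\end{prop}

\begin{pf}
Suppose that there are at least $r^2$ blocks. Split the first $r^2$ of them into
$r$ groups of $r$ consecutive blocks. In the $i$-th block of each group, apply
Lemma~\ref{le-kill} to the colour $i$. By Lemma~\ref{le-prod}~$ii)$, some path
over these blocks has lag at most $r^2D_3$ and is not of constant colour on any
group. It changes colour at least $r$ times. But there are only $r$ colours, and
by Lemma~\ref{le-colour}~$ii)$ it never returns to a colour that it has left.
This is a contradiction.

So $e$ is a product of at most $r^2$ walks of lag at most $D_2$, counting the
remainder. Its lag is at most $r^2g(D_2)\leq D^*$.
\end{pf}

\subsection{The bound on defects and the decision procedure}

\begin{prop}\label{pr-bound}
There is an explicit integer $C=W^{n^{O(n)}}$, depending only on $n$ and $W$,
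such that \BD{} implies that all defects are at most $C$.
\end{prop}

\begin{pf}
Set $K_{n+1}=W$. Given $K_{r+1}$, take $D=2g(K_{r+1})$ and set $K_r=2g(D^*)$. We
show, for $r=n+1,n,\dots,1$, that every walk $e$ with $\rk_{K_r}(e)\geq r$ has
lag at most $K_r$. For $r=n+1$ there is no such walk.

Let $r\leq n$. Cut $e$ from left to right as $e_1\cdots e_me'$, where $e_t$ is
the shortest nonempty prefix of what remains with $\rk_{K_{r+1}}(e_t)\leq r$, and
$e'$ has no such prefix. The walk $e'$, and each $e_t$ deprived of its last edge,
are empty or have $\rk_{K_{r+1}}$ at least $r+1$. By induction, they have lag at
most $K_{r+1}$. If $m=0$ we are done. Otherwise, Lemma~\ref{le-prod}~$iii)$ shows
that each $e_t$ has lag at most $D$. Moreover $\rk_D(e_t)\leq r$ and, by
Lemma~\ref{le-lanes},
\[
\rk_{D^*}(e_1\cdots e_m)\geq\rk_{K_r}(e)\geq r .
\]
By Proposition~\ref{pr-const}, $e_1\cdots e_m$ has lag at most $D^*$. Hence $e$
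has lag at most $2g(D^*)=K_r$.

Every walk of $\G$ has rank at least $1$. So all lags are at most $K_1$, and all
defects are at most $C=2K_1$. Passing from $K_{r+1}$ to $K_r$ involves a fixed
number of applications of $g$, of additions, and of multiplications by factors
$2^{O(n^2)}$. Thus $K_r\leq K_{r+1}^{\,n^{O(1)}}$, and $C=W^{n^{O(n)}}$.
\end{pf}

We can now state and prove the main result.

\begin{thm}\label{th-main}
$i)$ Deciding whether the series of a max-plus automaton with rational weights is
unambiguous is EXPSPACE-complete. So is deciding whether it is sequential. Both
problems are already EXPSPACE-hard over two letters, with weights in
$\{-1,0,1\}$.

\noindent $ii)$ Let an automaton have $n$ states and integer weights in $[-W,W]$,
with $n,W\geq2$. If its series is unambiguous (resp.\ sequential), one can build
an equivalent unambiguous (resp.\ sequential) automaton with $W^{n^{O(n)}}$
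states. For $n=3k+2$ and weights in $\{-1,0,1\}$, at least $2^{2^k}$ states may be
needed in both cases.
\end{thm}

\begin{pf}
The lower bounds are Propositions~\ref{pr-big} and~\ref{pr-hard}. For the upper
bounds, the case of an empty support is trivial. Otherwise, take $C$ from
Proposition~\ref{pr-bound}. By Proposition~\ref{pr-def}, $S$ is unambiguous if
and only if $\U_C$ never fails. A configuration of $\U_C$ takes $n^{O(n)}\log W$
bits, and a failure can be found by guessing a walk edge by edge. By Savitch's
theorem, this test is in EXPSPACE.

If there is no failure, $\U_C$ is a trim unambiguous automaton for $S$, with
$d=W^{n^{O(n)}}$ states and weights in $[-W,W]$. By Theorem~\ref{th-twin}, $S$ is
sequential if and only if $\U_C$ has the twin property. This property fails if
and only if the accessible part of the product of $\U_C$ with itself has a
circuit whose two components have different weights. Such a circuit can be taken
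simple, hence of length at most $d^2$. It can be guessed, and its weights added
up, in exponential space.

Finally, assume the twin property, and consider two paths of $\U_C$ that start at
initial states and have the same label. Deleting simultaneous circuits does not
change the difference of their weights, so this difference is at most $2Wd^2$. By
Proposition~\ref{pr-def}~$iii)$, each vector of the weighted subset construction
of $\U_C$ thus has at most $2^n$ finite coordinates, all in $[-2Wd^2,0]$. The
number of such vectors is at most
$\bigl(d(2Wd^2+1)+1\bigr)^{2^n}=W^{n^{O(n)}}$.
\end{pf}

For a fixed number of states, the same procedures run in polynomial space. Two
questions are not settled here. The top exponent in the worst-case number of
states is only located between $\Omega(n)$ and $O(n\log n)$. Also,
Proposition~\ref{pr-real} says nothing about Turing machines working over a fixed
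group of irrational weights such as $\Z+\sqrt2\,\Z$.

\end{document}
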